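\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}

\title{High-Genus Asymptotics for the Character Ratio\\ under Jack Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The connected moments of the Jack deformation of the character ratio are the $b$-deformed simple Hurwitz numbers. We obtain an asymptotic equivalent for these numbers when the genus is proportional to the degree, uniformly in the Jack parameter $\alpha\ge1$. Duality covers $\alpha<1$, and the case $\alpha=2$ enumerates high-genus coverings by surfaces that need not be orientable. The proof represents the connected moments by clusters of a one-dimensional gas. A large cluster has the shape of a Toda soliton, and the dependence on $\alpha$ comes from a Gumbel law for its leftmost point.
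\end{abstract}

\section{Introduction and main results}

Let $\alpha>0$. For a box $\square$ in row $i$ and column $j$ of a partition $\lambda$, let $a(\square)$ and $l(\square)$ be its arm and leg, and let $c_\alpha(\square)=\alpha(j-1)-(i-1)$. The Jack measure on partitions of $n$ is
\[
\PP_\alpha(\{\lambda\})=\frac{\alpha^n n!}{\prod_{\square\in\lambda}(\alpha a(\square)+l(\square)+1)(\alpha a(\square)+l(\square)+\alpha)} .
\]
Put
\[
S_{n,\alpha}=\sum_{\square\in\lambda}c_\alpha(\square),\qquad W_{n,\alpha}=S_{n,\alpha}\Big/\sqrt{\alpha\tbinom n2}.
\]
For $\alpha=1$ the measure is the Plancherel measure, and $W_{n,1}$ is the normalized character ratio at a transposition. Kerov \cite{Ke} found that $W_{n,1}$ is asymptotically normal. Fulman \cite{Fu} extended this to Jack measures, and Do\l\k{e}ga and F\'eray \cite{DF} treated all Jack characters. Chen, Rai\v{c} and Th\`anh \cite{CRT} obtained uniform and non-uniform Kolmogorov bounds, and moment bounds, in which $\alpha$ may vary with $n$.

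All moments of $W_{n,\alpha}$ are governed by a single array of numbers. Let $M_n^{(\alpha)}(t)=\E_\alpha e^{tS_{n,\alpha}}$, and define $K_n^{(\alpha)}$ and $H^{(\alpha)}_{n,\ell}$ by the formal identities
\begin{equation}\label{defH}
\log\sum_{n\ge0}M^{(\alpha)}_n(t)\frac{z^n}{n!}=\sum_{n\ge1}K_n^{(\alpha)}(t)\frac{z^n}{n!},\qquad
K_n^{(\alpha)}(t)=\sum_{\ell\ge0}H^{(\alpha)}_{n,\ell}\frac{t^\ell}{\ell!}.
\end{equation}
If the size of the partition is Poisson with mean $z$, then the $\ell$-th cumulant of the content sum is $\sum_nH^{(\alpha)}_{n,\ell}z^n/n!$. The normal approximation involves only the first few entries. For instance, $H^{(\alpha)}_{2,3}=\alpha(\alpha-1)$ is the source of the term $\sqrt\alpha/n$ in the rate conjectured in \cite{Fu}. Transposing $\lambda$ gives
\begin{equation}\label{dual}
K_n^{(\alpha)}(t)=K_n^{(1/\alpha)}(-\alpha t),\qquad H^{(\alpha)}_{n,\ell}=(-\alpha)^\ell H^{(1/\alpha)}_{n,\ell},
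\end{equation}
so it is enough to study $\alpha\ge1$.

These numbers also count surfaces. The integer $H^{(1)}_{n,\ell}$ is the number of transitive factorizations of the identity of the symmetric group into $\ell$ transpositions. It enumerates connected simple coverings of the sphere of degree $n$ and genus $g$, where $\ell=2n-2+2g$. For general $\alpha=1+b$, the $H^{(\alpha)}_{n,\ell}$ are, up to normalization, the simple $b$-Hurwitz numbers of Chapuy and Do\l\k{e}ga \cite{CD}. They enumerate coverings by surfaces that need not be orientable, with $2g$ any nonnegative integer, and at $\alpha=2$ all such coverings have the same weight.

For $\alpha=1$, the asymptotics at fixed $g$ and at fixed $n$ can be found in Dubrovin, Yang and Zagier \cite{DYZ}. Accadia, Lewa\'nski and Ruzza \cite{ALR} treat fixed degree for a large family that includes $b$-Hurwitz numbers. Louf and Teyssier \cite{LT} treat orientable coverings with $2g/n-\log n\to\infty$. In the \emph{high-genus} regime $g\asymp n$, Budzinski and Louf \cite{BL} counted orientable triangulations up to a factor $e^{o(n)}$. Chapuy, Louf and Walsh \cite{CLW} did the same for disconnected Hurwitz numbers at $\alpha=1$, and asked for the connected analogue. Equivalents for some one-face models are obtained from linear recurrences in \cite{EFLW,BaL}. We know of no high-genus estimate for $H_{n,\ell}^{(\alpha)}$ with $\alpha\ne1$, even at exponential order.

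This paper gives an asymptotic equivalent for every $\alpha$. The case $\alpha=1$ follows from the Toda equation, and we treat it in the Appendix as an input. Our subject is general $\alpha$, where no such equation is available.

Throughout, $C$ and $c$ are positive constants that may change from line to line, and $k(x)=\max(1-|x|,0)$. For $\kappa>0$ we put
\begin{gather*}
w=\frac{\kappa^2}{\sinh^2\kappa},\qquad s=1-\kappa\coth\kappa-\log w,\qquad \psi=w-1-\log w,\\
\sigma^2=w+(1-2w)\kappa\coth\kappa .
\end{gather*}
Differentiation gives
\begin{equation}\label{der}
(\kappa s)'=\psi,\qquad 2+\kappa s'=\kappa\coth\kappa+w,\qquad \kappa(\kappa\coth\kappa+w)'=\sigma^2 .
\end{equation}
The function $\psi$ is increasing and convex with $\psi(0+)=0$, so $s>0$ and $s'>0$. The inequality $\sigma^2>0$ is the hyperbolic Wilker inequality $(\sinh\kappa/\kappa)^2+(\tanh\kappa)/\kappa>2$. Thus $\kappa\coth\kappa+w$ increases from $2$ to $\infty$.

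Since $w<1$, the contraction principle gives a unique $p:\R\to[0,1]$ with
\begin{equation}\label{defp}
p(x)=1\quad(x<0),\qquad p(x)=1-e^{-w\,(k*p)(x)}\quad(x\ge0).
\end{equation}
We define
\begin{equation}\label{defgamma}
\gamma=\gamma(\kappa)=2\kappa\int_\R e^{2\kappa x}\big(p-w\,k*p\big)(x)\,dx .
\end{equation}
By Lemma \ref{brw}, $\gamma$ is finite, positive and continuous in $\kappa$.

\begin{thm}\label{main}
Fix $2<a_1<a_2$. For an integer $\ell\in[a_1n,a_2n]$, let $\kappa$ solve $\kappa\coth\kappa+w=\ell/n$, and put
\[
h_{n,\ell}=\frac{\sqrt{1-w}}{4\pi\sigma\sinh\kappa}\;\ell!\;n^{n-1}\Big(\frac n{2\kappa}\Big)^{\ell-2n}e^{ns}.
\]
Then, as $n\to\infty$, uniformly in $\ell$ and in $\alpha\in[1,\infty)$,
\[
H^{(\alpha)}_{n,\ell}=\alpha^{\ell-n+1}\,\Gamma\Big(1+\frac1\alpha\Big)(\gamma n)^{1-1/\alpha}\,h_{n,\ell}\,\Big(1+(-1)^\ell\alpha^{2n-2-\ell}+o(1)\Big).
\]
\end{thm}

\begin{rem}
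For fixed $\alpha>1$ the last factor tends to $1$. In particular, for both parities of $\ell$,
\[
H^{(2)}_{n,\ell}\sim2^{\ell-n}\sqrt{\pi\gamma n}\;h_{n,\ell}.
\]
For $\alpha=1$ and even $\ell$ the theorem reads $H^{(1)}_{n,\ell}\sim2h_{n,\ell}$. The dependence on parity disappears in the window $\alpha-1\asymp1/n$. If $\ell$ is odd and $\alpha-1=o(1/n)$, the theorem gives only an upper bound. We do not treat $\ell/n\to2$ or $\ell/n\to\infty$.
\end{rem}

Theorem \ref{main} is deduced from the following estimate for the Laplace transform.

\begin{thm}\label{laplace}
Fix $\alpha_0>0$. Uniformly in $\alpha\ge\alpha_0$ and in $\kappa$ in a compact subset of $(0,\infty)$,
\[
K_n^{(\alpha)}\Big(\frac{2\kappa}{\alpha n}\Big)\sim\alpha\,\Gamma\Big(1+\frac1\alpha\Big)(\gamma n)^{1-1/\alpha}\,\frac{\sqrt{1-w}}{2\sqrt{2\pi n}\,\sinh\kappa}\Big(\frac{4\kappa^2e^{s}}{\alpha n}\Big)^n .
\]
\end{thm}

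In Section \ref{sec:gas} we express $K_n^{(\alpha)}$ through a random connected graph on the line. In this model $\alpha$ enters only through an exponential tilt of the distance from the mean of the points to the leftmost point. Section \ref{sec:shape} finds the limit law of that distance, and Section \ref{sec:proofs} completes the proofs.

\section{A cluster representation for Jack measures}\label{sec:gas}

The next proposition translates theorems of Haiman and Cavey on the Hilbert scheme of points into the language of Jack measures. The identity \eqref{hilb} behind it is not new. See also \cite{CM} for a more general formula of the same kind.

\begin{prop}\label{gas}
For all $\alpha,t>0$,
\[
M_n^{(\alpha)}(t)=t^n\int_{[0,\infty)^n}\exp\Big(-t\sum_ix_i+\alpha t\sum_{i<j}k(x_i-x_j)\Big)dx .
\]
Equivalently, $M_n^{(\alpha)}(t)=\E\exp\big(\alpha\sum_{i<j}(t-|E_i-E_j|)_+\big)$ for independent standard exponential variables $E_1,\dots,E_n$.
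\end{prop}

\begin{proof}
Let $A^r$ be the span of the products of $r$ polynomials in $x_1,y_1,\dots,x_n,y_n$ that alternate under the diagonal action of the symmetric group. Write $\mathsf n(\lambda)=\sum_i(i-1)\lambda_i$. By Haiman \cite{H1,H2}, for all large $r$ the bigraded Hilbert series of $A^r$ is the left side of \eqref{hilb} below.

By Cavey \cite[Section 3]{Ca}, the lexicographic trailing monomials of $A^r$ are exactly the $x^py^q$ such that $0\le p_1\le\dots\le p_n$, such that $q_j\ge\sum_{i<j}(r-p_j+p_i)_+$ for all $j$, and such that $q_{j+1}\ge q_j+r$ whenever $p_{j+1}=p_j$. Summing over $q$ gives
\begin{equation}\label{hilb}
\sum_{\lambda\vdash n}\frac{u^{r\mathsf n(\lambda')}v^{r\mathsf n(\lambda)}}{\prod_{\square}(1-u^{a+1}v^{-l})(1-u^{-a}v^{l+1})}
=\sum_{0\le p_1\le\dots\le p_n}\frac{v^{\sum p_i}\,u^{\sum_{i<j}(r-p_j+p_i)_+}}{\prod_m(u;u)_{\#\{i:p_i=m\}}},
\end{equation}
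where $(u;u)_j=(1-u)\cdots(1-u^j)$.

Take $u=e^{-\xi/r}$ and $v=e^{-t/r}$, with $\xi/t$ positive and irrational. Divide by $r^{2n}$ and let $r\to\infty$. The right side is a Riemann sum in which ties are negligible, so
\[
\sum_{\lambda\vdash n}\frac{e^{-\xi\mathsf n(\lambda')-t\mathsf n(\lambda)}}{\prod_\square(\xi(a+1)-tl)(t(l+1)-\xi a)}
=\frac1{n!\,\xi^n}\int_{[0,\infty)^n}e^{-t\sum x_i-\xi\sum_{i<j}k(x_i-x_j)}dx .
\]
Both sides are meromorphic in $\xi$. Set $\xi=-\alpha t$ and use $S_{n,\alpha}=\alpha\mathsf n(\lambda')-\mathsf n(\lambda)$.
\end{proof}

For a loopless multigraph $G$ on $\{1,\dots,n\}$ with multiplicities $m_{ij}$, write $|G|=\sum_{i<j}m_{ij}$ and
\[
\Pi_J(x,G)=\prod_{i<j}\frac{(Jk(x_i-x_j))^{m_{ij}}}{m_{ij}!},\qquad X=J\sum_{i=1}^n\big(x_i-\min_jx_j\big).
\]
Define
\[
B_n(J,\theta)=\sum_{G\text{ connected}}\int e^{-\theta X}\,\Pi_J(x,G)\,dx_2\cdots dx_n\quad(x_1=0),\qquad B_n(J)=B_n(J,0).
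\]
The sum of $\Pi_J$ over all $G$ is $\exp(J\sum_{i<j}k(x_i-x_j))$. By the exponential formula, $K_n^{(\alpha)}$ is therefore obtained from Proposition \ref{gas} by keeping only connected $G$. Integrating out the common translation gives
\begin{equation}\label{KB}
K_n^{(\alpha)}(t)=\frac{t^{n-1}}n\,B_n(\alpha t,1/\alpha).
\end{equation}
Both sides are entire, so \eqref{KB} holds for complex $t$.

For $J>0$, let $\PP$ be the law of the \emph{cluster} $(x,G)$, with density $\Pi_J(x,G)/B_n(J)$ on connected $G$ and with $x$ taken modulo translation. This law does not involve $\alpha$, and
\begin{equation}\label{tilt}
B_n(J,\theta)=B_n(J)\,\E e^{-\theta X}.
\end{equation}

From now on $J=2\kappa/n$, where $\kappa$ lies in a compact subset of $(0,\infty)$, and all estimates are uniform in $\kappa$. An event is \emph{negligible} if its probability is $O(n^{-D})$ for every $D$. The following estimate is proved in the Appendix.

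\begin{prop}\label{planch}
$B_n(J,1)\sim\sqrt{w(1-w)/(2\pi n)}\;(2\kappa e^{s})^n$.
\end{prop}

\section{The shape and the leftmost point of a large cluster}\label{sec:shape}

Let $F_*(x)=(1+e^{-2\kappa x})^{-1}$ and $\rho_*=F_*'$. The density $\rho_*$ is the profile of the soliton of the Toda lattice \cite{To}. We first show that it solves a variational problem, by identifying the deficit with a relative entropy. The stability statement uses the sliding method \cite{BN}.

\begin{lem}\label{var}
Let $\rho$ be a bounded, compactly supported probability density with distribution function $F$. Put $\varphi=2\kappa\,k*\rho$ and
\[
I(\rho)=\int\rho\log\frac{2\sinh(\varphi/2)}{\rho}.
\]
Then $I(\rho)\le\log(2\kappa)+s$. If $I(\rho)\ge\log(2\kappa)+s-\varepsilon^2$, then $\sup_x|F(x)-F_*(x-x_0)|\le C\varepsilon$ for some $x_0$.
\end{lem}

\begin{proof}
Put $A(x)=2\kappa\int_x^{x+1}F-\kappa$, so that $\varphi(x)=A(x)-A(x-1)$. Put $g(u)=e^\kappa-2u\sinh\kappa$ and
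\[
h(x)=\frac w{2\kappa}\,g(F(x))\big(e^{A(x)}-e^{A(x-1)}\big)\ge0 .
\]
We have $\int(e^{A(x)}-e^{A(x-1)})dx=2\sinh\kappa$. Since $A'(x)=2\kappa(F(x+1)-F(x))$, we also have
\[
\int F(x)\big(e^{A(x)}-e^{A(x-1)}\big)dx=e^\kappa-\int e^{A(x)}\big(F(x+1)-F(x)\big)dx=e^\kappa-\frac{\sinh\kappa}\kappa .
\]
Hence $\int h=1$, whatever $\rho$ is.

The difference of two independent samples from $\rho$ is symmetric, so $\int\rho(x)(A(x)+A(x-1))dx=0$. Moreover $\int\rho\log g(F)=\int_0^1\log g=\kappa\coth\kappa-1$. Therefore
\begin{equation}\label{entropy}
I(\rho)=\log(2\kappa)+s-\int\rho\log(\rho/h),
\end{equation}
which proves the first claim.

For $F=F_*$ one finds $e^{A(x)}=e^{-\kappa}+2F_*(x)\sinh\kappa$ and $e^{-A(x-1)}=g(F_*(x))$. Thus in this case $h=\rho_*$, and
\begin{equation}\label{soliton}
\rho_*=\frac w{2\kappa}\big(e^{2\kappa\,k*\rho_*}-1\big).
\end{equation}

For the second claim we may assume that $\varepsilon$ is small. Pinsker's inequality gives $\int|\rho-h|\le2\varepsilon$. Divide $\rho-h$ by $g(F)$ and integrate up to $x$. This gives $F=\cT F+O(\varepsilon)$ uniformly, where
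\[
\cT F(x)=V^{-1}\Big(\int_{x-1}^xe^{A}\Big),\qquad V(u)=e^{-\kappa}+\frac{\sinh\kappa}\kappa\big(\kappa-\log g(u)\big).
\]
Likewise $\cT F_*=F_*$.

The operator $\cT$ is defined on functions with values near $[0,1]$. Its derivative has a kernel between $ck(x-y)$ and $Ck(x-y)$. At each of the constant functions $0$ and $1$ this kernel equals $wk(x-y)$. Fix $w'\in(w,1)$. Choose $\tau>0$ so that the kernel at $x$ has mass at most $w'$ whenever the function stays within $3\tau$ of $0$, or of $1$, on $[x-1,x+1]$. Choose $R$ so that $F_*$ is within $\tau$ of $0$ or $1$ for $|x|\ge R-1$.

Let $\eta=C_1\varepsilon$ with $C_1$ large. Translate $F$ so that $D=F_*+\eta-F$ is nonnegative and vanishes at some point $x_1$. Then
\[
D=\big[F_*+\eta-\cT(F_*+\eta)\big]+\big[\cT(F_*+\eta)-\cT F\big]+O(\varepsilon).
\]
The second bracket is at least $c\,k*D$. The first is at least $-C\eta$ everywhere, and at least $(1-w')\eta$ for $|x|\ge R$. Hence $|x_1|<R$, and $c\,k*D\le D+C\eta$.

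Iterating the last inequality $\lceil2R\rceil+4$ times and evaluating at $x_1$ gives $\int_{-R-3}^{R+3}D\le C\eta$. It follows that $|F-F_*|\le Ck*|F-F_*|+C\varepsilon\le C\eta$ on $[-R-2,R+2]$. By monotonicity, $F$ is within $2\tau$ of $0$ or $1$ for $|x|\ge R-1$. So for $|x|\ge R$ we have $|F-F_*|(x)\le w'\sup|F-F_*|+C\varepsilon$. The claim follows.
\end{proof}

Let $F_n$ be the empirical distribution function of $x_1,\dots,x_n$.

\begin{prop}\label{shape}
We have $\log B_n(J)=n\log(2\kappa)+ns+O(n^{4/5})$. Outside a negligible event, there is $x_0$ with $\sup_x|F_n(x)-F_*(x-x_0)|\le Cn^{-1/10}$.
\end{prop}

\begin{proof}
The lower bound follows from $B_n(J)\ge B_n(J,1)$ and Proposition \ref{planch}.

Let $\Lambda\in[n^{1/5},2n^{1/5}]$, and wrap the line around the circle $\R/\Lambda\mathbb Z$. A cluster is determined by its image, because $G$ is connected and its edges have length less than $1$. So it suffices to bound the same integrals on the circle, with $k$ periodized.

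Put $\varphi_n=J\sum_jk(\cdot-x_j)$, and let the $m_{ij}$ be independent Poisson variables with means $Jk(x_i-x_j)$. Explore the component of vertex $1$. A vertex $i$ is discovered when the total intensity between it and the explored vertices exceeds an independent standard exponential threshold. Hence the probability of connectivity is at most $\prod_{i\ge2}(1-e^{-\varphi_n(x_i)})$. As $\varphi_n(x_1)\ge J$, we get
\[
\sum_{G\text{ connected}}\Pi_J(x,G)\le Cn\prod_{i=1}^n2\sinh(\varphi_n(x_i)/2).
\]

By rotation invariance we may also integrate over $x_1$. Divide the circle into $\lceil n^{3/5}\rceil$ cells of equal length $\delta\asymp n^{-2/5}$. Fix the number of points in each cell, and let $\rho$ be the corresponding histogram density. The configurations with these counts have volume at most $\exp(-n\int\rho\log\rho)$.

Cut the circle open at a point whose $1$-neighbourhood $U$ has $\rho$-mass at most $2/\Lambda$. Regard $\rho$ as a density on the line, with $\varphi$ as in Lemma \ref{var}. For $y$ in the cell of $x_i$,
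\[
\varphi_n(x_i)\le\varphi(y)+C\delta+C\Lambda^{-1}\mathbf 1_U(y).
\]
On an interval of length $1/2$, $\varphi$ is at least $\kappa$ times the $\rho$-mass of that interval. Hence $\int\rho/\varphi\le C\Lambda$ and $\int_U\rho/\varphi\le C$. The given counts therefore contribute at most
\[
Cn\exp\big(nI(\rho)+Cn\delta\Lambda+Cn/\Lambda\big)\le\exp\big(nI(\rho)+Cn^{4/5}\big).
\]
There are $\exp(O(n^{3/5}\log n))$ choices of counts, so Lemma \ref{var} gives the upper bound on $B_n(J)$.

The same lemma shows that the following event $\mathcal E_\Lambda$ has probability at least $1-e^{-n^{4/5}}$: for some cut of the circle, the empirical distribution function is within $Cn^{-1/10}$ of a translate of $F_*$.

It remains to unwrap. By Fubini's theorem, outside a negligible event $\mathcal E_\Lambda$ holds for at least half of the values of $\Lambda$. Let $R=\log^2n$. On $\mathcal E_\Lambda$, all but a fraction $O(n^{-1/10})$ of the differences $x_i-x_j$ lie within $R$ of $\Lambda\mathbb Z$. A fixed number of modulus greater than $R$ has this property only for a proportion $O(Rn^{-1/5})$ of the values of $\Lambda$. Hence all but a fraction $O(n^{-1/10})$ of the differences have modulus at most $R$.

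So some interval of length $2R$ contains all but a fraction $O(n^{-1/10})$ of the points. The wrapping is an isometry on this interval. If the cut in $\mathcal E_\Lambda$ falls inside its image, one of the two pieces holds a fraction $O(n^{-1/10})$ of the points. Thus $\mathcal E_\Lambda$ gives the claim.
\end{proof}

The \emph{core} $\cC$ of $G$ is what remains after vertices of degree one are deleted repeatedly, degrees being counted with multiplicity. The decomposition into a core and a forest is classical in the enumeration of connected graphs; see \cite{PW}. Let $v$ be the number of vertices of $\cC$, and let $\omega=1-v/n$. Let $D_i$ be the set of vertices, including $i$, outside the largest component of $G-i$.

\begin{lem}\label{core}
Outside a negligible event, $|\omega-w|\le n^{-1/12}$ and $\max_i|D_i|\le n^{1/4}$.
\end{lem}

\begin{proof}
Keep $J$ fixed, and put $b_m=B_m(J)/m!$. For $m\asymp n$, Proposition \ref{shape} gives
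\begin{equation}\label{bm}
\log b_m=m\log(eJ)+m\,s(mJ/2)+O(n^{4/5}).
\end{equation}
By \eqref{der}, the main term has derivative $\log(Je^w/w)$ at $m=n$, and its second derivative is positive and of order $1/n$. Trees contribute $n^{n-2}J^{n-1}$ to $B_n(J)$, an exponentially small fraction because $s>0$.

Let $b_{m,v}$ be the part of $b_m$ with core size $v$. There are $vm^{m-v-1}$ forests on $m$ vertices with $v$ given roots, and $\int k=1$. Hence
\[
\varrho(m,v):=\frac{b_{m+1,v}}{b_{m,v}}=J\Big(1+\frac1m\Big)^{m-v-1}\frac{m+1}{m+1-v}.
\]
This ratio increases with $v$. It equals $(1+O(1/m))Je^{y}/y$ when $y=1-v/m$ is bounded away from $0$.

Let $\varepsilon=n^{-1/12}$ and $d=\lfloor c_1\varepsilon n\rfloor$, with $c_1$ small. If $1-v/n\le w-\varepsilon$, then $\varrho(m,v)\ge e^{c\varepsilon}Je^w/w$ for $n\le m<n+d$. Comparing with $b_{n+d}$ and using \eqref{bm}, we obtain
\[
\PP(\omega\le w-\varepsilon)\le\exp\big(-c\varepsilon d+Cd^2/n+Cn^{4/5}\big)\le e^{-cn^{5/6}}.
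\]
Comparison with $b_{n-d}$ bounds $\PP(\omega\ge w+\varepsilon)$ in the same way.

Next, consider the ways of writing $G$ as a union of two connected multigraphs on $j$ and $n+1-j$ vertices that share exactly one vertex. Their expected number is $j(n+1-j)\,b_jb_{n+1-j}/b_n$. Fix a small $c_2>0$. For $c_2n\le j\le(n+1)/2$ this is exponentially small, by \eqref{bm} and the strict convexity of $\kappa s(\kappa)$.

Let $n^{1/4}\le j\le c_2n$. A union bound over spanning trees gives $b_j\le J^{-1}(eJ)^je^{Jj^2/2}$. By the first part of the proof, at least half of $b_{n+1-j}$ comes from $v=(1-w+O(c_2))n$. For these $v$ we have $\varrho(m,v)\ge eJe^{\psi/2}$ when $n+1-j\le m<n$. Hence $b_{n+1-j}\le2b_n(eJe^{\psi/2})^{1-j}$, and the expected number is at most $n^Ce^{-cj}$.

So outside a negligible event there is no such splitting with both parts of size at least $n^{1/4}$. This gives the bound on $|D_i|$.
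\end{proof}

\begin{prop}\label{gumbel}
Uniformly for $\theta$ in a bounded subset of $[0,\infty)$,
\[
\E e^{-\theta X}\sim\Gamma(1+\theta)(\gamma n)^{-\theta}.
\]
\end{prop}

\begin{proof}
We may assume that $\kappa$ and $\theta$ converge. It suffices to show that $\gamma ne^{-X}$ converges in law to a standard exponential variable and that all its moments are bounded. Note that $X=2\kappa(\bar x-\min_ix_i)$, where $\bar x$ is the mean of the points.

Condition on $\cC$ and on the positions of its vertices, with $|\omega-w|\le n^{-1/12}$. The rest of the cluster is a uniform forest rooted at $\cC$, with independent displacements of density $k$ along its edges. Equivalently, it consists of $v$ independent branching random walks with Poisson$(\omega)$ offspring, conditioned on their total size $Z_v$ being $n$; see \cite[Chapter 6]{Pi}. We write $\PP^\circ$ for the unconditioned law.

Under $\PP^\circ$ the tree sizes have exponential tails, and $Z_v$ has mean $n$. By the local limit theorem,
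\begin{equation}\label{llt}
\PP^\circ(Z_v=n)\asymp n^{-1/2},\qquad \max_{v'\ge v/2,\ m}\PP^\circ(Z_{v'}=m)\le Cn^{-1/2},\qquad \frac{\PP^\circ(Z_{v-r}=n-j)}{\PP^\circ(Z_v=n)}\to1,
\end{equation}
the last uniformly for $r,j\le\log^3n$.

\smallskip\noindent\emph{Step 1: the bulk of the core.}
Let $F_\cC(x)=n^{-1}\#\{i\in\cC:x_i\le x\}$. The mean of $F_n$ under $\PP^\circ$ is $\bar F=\sum_{r\ge0}\omega^rk^{*r}*F_\cC$. Apply Bernstein's inequality at $n$ quantiles of $\bar F$, and use \eqref{llt}. This gives $\sup|F_n-\bar F|\le n^{-1/3}$ outside a negligible event.

Place the origin at the median of $\bar F$. Call the core \emph{regular} if $|\omega-w|\le n^{-1/12}$ and $\sup|\bar F-F_*|\le Cn^{-1/10}$. By Proposition \ref{shape} and Lemma \ref{core}, outside a negligible event the core is regular and
\begin{equation}\label{Fn}
\sup|F_n-F_*|\le Cn^{-1/10}.
\end{equation}
Since $F_\cC=\bar F-\omega k*\bar F$, a regular core satisfies
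\begin{equation}\label{FC}
\sup|F_\cC-(F_*-wk*F_*)|\le Cn^{-1/12}.
\end{equation}

By \eqref{soliton}, the even function $\rho_*-wk*\rho_*$ is $O(e^{-4\kappa|x|})$. The function $\tilde k(y)=wk(y)e^{2\kappa y}$ is a probability density with mean $\mu=\coth\kappa-1/\kappa$. The function $f_*=e^{2\kappa x}\rho_*$ increases from $0$ to $2\kappa$. Hence
\[
\int e^{-2\kappa x}(\rho_*-wk*\rho_*)\,dx=\int(f_*-\tilde k*f_*)\,dx=2\kappa\mu .
\]
Define $y_0$ by $e^{2\kappa y_0}=n^{1/24}$. For a regular core, \eqref{FC} and integration by parts give
\begin{equation}\label{near}
\frac1n\sum_{i\in\cC,\ x_i\ge-y_0}e^{-2\kappa x_i}=2\kappa\mu+O(n^{-1/24}).
\end{equation}

\smallskip\noindent\emph{Step 2: the tail of the core.}
Let $f(x)=\min(e^{-\nu x},n^2)$ with $\nu=2\kappa-1/\log n$. Let $\hat x$ be the median of all the points, which does not depend on $G$. Put
\[
N=\E\sum_{i=1}^nf(x_i-\hat x),\qquad N'=\E\sum_{i\in\cC}f(x_i-\hat x)\mathbf 1(x_i-\hat x<1-y_0).
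\]
Negligible events contribute $o(1)$ to these expectations. Outside them $\hat x=o(1)$, so replacing $\hat x$ by $0$ changes $f$ by a bounded factor.

For a regular core, $\omega k*f\le(1-c/\log n)f$. By the formula for the number of forests, a root has on average
\[
(1+r/v)\,n^{-r}(n-v)(n-v-1)\cdots(n-v-r+1)\le(1+r/v)\,\omega^r
\]
descendants in generation $r$. Summing over $r$ and using \eqref{near}, we obtain
\begin{equation}\label{N1}
N\le C(n+N')\log n .
\end{equation}

For a bound in the other direction, note that adding an edge to a connected multigraph creates an edge that is not a bridge. So for every $\Phi\ge0$,
\begin{equation}\label{mecke}
\E\sum_{e\text{ not a bridge}}\Phi(x,G-e,e)=\E\sum_{j<j'}Jk(x_j-x_{j'})\,\Phi(x,G,\{j,j'\}).
\end{equation}
If $i\in\cC$, then some non-bridge edge is incident to $i$ or has both ends in $D_i$. Indeed, if all edges at $i$ are bridges, then two of them lead to distinct components of $G-i$ that contain cycles, and one of these components is not the largest. When $|D_i|\le n^{1/4}$, deleting such an edge does not change $D_i$.

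The pairs incident to $i$ have total intensity at most $2\kappa F_n(x_i+1)$. By \eqref{Fn} this is $O(n^{-1/24})$ when $x_i-\hat x<1-y_0$. The pairs inside $D_i$ have total intensity at most $Jn^{1/2}$. Thus \eqref{mecke} and Lemma \ref{core} give $N'\le Cn^{-1/24}N+1$. Together with \eqref{N1}, this yields
\[
N=O(n\log n),\qquad N'=O(n^{23/24}\log n).
\]

By Markov's inequality and reflection symmetry, $\max_i|x_i|\le C\log n$ with probability $1-o(1)$. For $-C\log n\le x\le0$ we have $e^{-2\kappa x}\le Cf(x)$. Hence, with probability $1-o(1)$, the core is regular and
\begin{equation}\label{typical}
\frac1n\sum_{i\in\cC}e^{-2\kappa x_i}=2\kappa\mu+o(1),\qquad\max_{i\in\cC}e^{-2\kappa x_i}\le n^{29/30},\qquad\max_{i\in\cC}|x_i|\le C\log n .
\end{equation}
Also, \eqref{Fn} and the bound on $\max_i|x_i|$ show that $\bar x\to0$ in probability.

\smallskip\noindent\emph{Step 3: convergence in law.}
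Fix $u>0$ and define $y$ by $ne^{-2\kappa y}=u$. Condition on a regular core satisfying \eqref{typical}. Let $p_i$ be the $\PP^\circ$-probability that the tree rooted at $i$ has a point below $-y$. Apply Lemma \ref{brw} with $\kappa'$ defined by $w(\kappa')=\omega$. Since $\kappa'-\kappa=O(n^{-1/12})$, we have uniformly in $i$
\[
p_i=(1+o(1))\frac\gamma{2\kappa\mu}e^{-2\kappa(x_i+y)}.
\]
So $\sum_ip_i=\gamma u+o(1)$, $\max_ip_i\to0$ and $\min_ip_i\ge n^{-C}$.

Trees with more than $\log^2n$ vertices are negligible. By \eqref{llt}, for fixed $r$ the conditional probability that $r$ given trees all go below $-y$ is therefore $(1+o(1))$ times the product of their $p_i$. By the method of factorial moments, the number of such trees is asymptotically Poisson with mean $\gamma u$. Thus
\[
\PP(ne^{2\kappa\min x_i}\ge u)=e^{-\gamma u}+o(1).
\]
Since $\bar x\to0$, the variable $\gamma ne^{-X}$ is asymptotically standard exponential.

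\smallskip\noindent\emph{Step 4: moments.}
Condition on any regular core. By \eqref{FC} we can select at least $cn$, and at most $v/2$, core vertices with $x_i\le0$. Let $1\le u\le n$, with $y$ as above. By Lemma \ref{brw}, each selected tree goes below $-y$ with $\PP^\circ$-probability at least $cu/n$. Applying \eqref{llt} to the unselected trees gives
\[
\PP(ne^{2\kappa\min x_i}\ge u\mid\cC)\le Ce^{-cu}.
\]
For $u>n$ this probability is $0$.

Finally, $X=2\kappa\int_{\min x_i}^\infty(1-F_n)$. On the event \eqref{Fn} this gives $X\ge-2\kappa\min x_i-o(1)$ if $\min x_i\ge-\log^2n$, and $X\ge c\log^2n$ otherwise. So $ne^{-X}\le2ne^{2\kappa\min x_i}+1$ outside a negligible event, while $ne^{-X}\le n$ always. All moments of $ne^{-X}$ are therefore bounded.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{laplace}]
Apply \eqref{tilt} and Proposition \ref{gumbel} at $\theta$ and at $1$, and use Proposition \ref{planch}. Uniformly for bounded $\theta\ge0$, this gives
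\begin{equation}\label{Bfinal}
B_n(J,\theta)\sim\Gamma(1+\theta)(\gamma n)^{1-\theta}\sqrt{\frac{w(1-w)}{2\pi n}}\,(2\kappa e^s)^n .
\end{equation}
Take $\theta=1/\alpha$ and substitute into \eqref{KB}.
\end{proof}

The next lemma is the local limit theorem needed to extract coefficients.

\begin{lem}\label{saddle}
Let $\alpha\ge1/2$ and $t=J/\alpha$, and let $\ell=n(\kappa\coth\kappa+w)+o(\sqrt n)$. Then, uniformly in $\alpha$,
\[
\frac1{2\pi}\int_{-\pi/2}^{\pi/2}K_n^{(\alpha)}(te^{i\vartheta})e^{-i\ell\vartheta}\,d\vartheta\sim\frac{K_n^{(\alpha)}(t)}{\sigma\sqrt{2\pi n}} .
\]
\end{lem}

\begin{proof}
Let $\theta=1/\alpha$ and $Y=n-1+|G|$. Let $\mathbb Q$ be $\PP$ tilted by $e^{-\theta X}$. By \eqref{KB},
\begin{equation}\label{char}
\frac{K_n^{(\alpha)}(te^{i\vartheta})}{K_n^{(\alpha)}(t)}=\E_{\mathbb Q}\Big[e^{i\vartheta Y}e^{\theta X(1-e^{i\vartheta})}\Big].
\end{equation}
For real $u=O(n^{-1/2})$, \eqref{Bfinal} gives
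\[
\E_{\mathbb Q}e^{uY}=e^{(n-1)u}\frac{B_n(Je^u,\theta e^{-u})}{B_n(J,\theta)}=\exp\big(2nu+ns(\kappa e^u)-ns(\kappa)+o(1)\big).
\]
By \eqref{der}, $(Y-\ell)/(\sigma\sqrt n)$ is asymptotically standard normal under $\mathbb Q$.

The tilt decreases with $X$, so $X=O(\log n)$ in $\mathbb Q$-probability. By Jensen's inequality, for $|\vartheta|\le\pi/2$,
\begin{equation}\label{jensen}
\E_{\mathbb Q}e^{\theta X(1-\cos\vartheta)}\le\big(\E e^{-\theta X}\big)^{\cos\vartheta-1}\le n^{C(1-\cos\vartheta)}.
\end{equation}
For $\vartheta=u/\sqrt n$ with $u$ fixed, the last factor in \eqref{char} therefore tends to $1$ in $L^1(\mathbb Q)$. Hence \eqref{char} equals $e^{i\ell\vartheta}(e^{-\sigma^2u^2/2}+o(1))$.

To dominate the integrand, explore $G$ by breadth-first search. Reveal only the multiplicities between the current vertex and the undiscovered vertices. These determine that $G$ is connected. Given $x$ and the revealed data, the number of remaining edges is Poisson, with some mean $R$. The number of revealed edges exceeds $n-1$ by a variable that is stochastically dominated by a Poisson variable of mean $2\kappa$. So $R\le\varepsilon n$ implies $|G|\le(1+3\varepsilon)n$ outside a negligible event.

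On the other hand, \eqref{Bfinal} gives
\[
\E e^{-|G|}=\frac{B_n(J/e)}{B_n(J)}\le Ce^{-n(1+s(\kappa)-s(\kappa/e))}.
\]
Thus $\{R\le\varepsilon n\}$ is negligible when $\varepsilon$ is small. We condition on $x$ and the revealed data in \eqref{char}, and use \eqref{jensen} and $\E e^{-\theta X}\ge n^{-C}$. For $|\vartheta|\le\pi/2$, the modulus of \eqref{char} is then at most
\[
n^{C(1-\cos\vartheta)}e^{-\varepsilon n(1-\cos\vartheta)}+O(n^{-2}).
\]
The lemma follows by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $t=J/\alpha$. Cauchy's formula and \eqref{dual} give
\[
\frac{t^\ell H^{(\alpha)}_{n,\ell}}{\ell!}=\frac1{2\pi}\int_{-\pi/2}^{\pi/2}\Big(K_n^{(\alpha)}(te^{i\vartheta})+(-1)^\ell K_n^{(1/\alpha)}(Je^{i\vartheta})\Big)e^{-i\ell\vartheta}\,d\vartheta .
\]
By Lemma \ref{saddle} and Theorem \ref{laplace}, the contribution of the first term to $H^{(\alpha)}_{n,\ell}$ is
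\[
(1+o(1))\,\alpha^{\ell-n+1}\Gamma(1+1/\alpha)(\gamma n)^{1-1/\alpha}h_{n,\ell}.
\]

Suppose that $\alpha-1\le(\log n)^2/n$. Then Lemma \ref{saddle} also applies to the second term, with $1/\alpha$ and $\kappa/\alpha$ in place of $\alpha$ and $\kappa$. By \eqref{KB}, \eqref{Bfinal} and \eqref{der}, the ratio of the second contribution to the first is asymptotic to
\[
(-1)^\ell\alpha^{n-1}\frac{B_n(J/\alpha,\alpha)}{B_n(J,1/\alpha)}\sim(-1)^\ell\alpha^{2n-2-\ell}.
\]

Suppose instead that $\alpha-1>(\log n)^2/n$, and put $\alpha_1=\min(\alpha,2)$. By \eqref{KB}, $|K_n^{(1/\alpha)}(Je^{i\vartheta})|\le J^{n-1}B_n(J/\alpha)/n$ for $|\vartheta|\le\pi/2$. A connected multigraph has at least $n-1$ edges, so $B_n(J)/J^{n-1}$ increases with $J$. The ratio of the two contributions is therefore at most
\[
n^C\alpha_1^{n-1}\frac{B_n(J/\alpha_1)}{B_n(J)}\le n^Ce^{-n(s(\kappa)-s(\kappa/\alpha_1))}=o(1).
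\]
In this range $\alpha^{2n-2-\ell}=o(1)$ as well, and the theorem follows.
\end{proof}

\appendix
\section{Appendix}

We prove Proposition \ref{planch} and the lemma on branching random walks used in Section \ref{sec:shape}. The idea of checking a guessed asymptotic form by turning a recurrence into a random walk is taken from \cite{EFLW}.

\begin{proof}[Proof of Proposition \ref{planch}]
The series $\mathcal H(z)=\sum_nK_n^{(1)}(t)z^n/n!$ satisfies the Toda equation \cite{Ok,DYZ}
\[
(z\partial_z)^2\mathcal H=z\exp\big(\mathcal H(ze^t)+\mathcal H(ze^{-t})-2\mathcal H(z)\big).
\]
Let $t=2\delta\to0$. Write $\kappa_n=n\delta$, $w_n=w(\kappa_n)$ and $\psi_n=\psi(\kappa_n)$. Put
\[
u_n=\frac{n^2K_n^{(1)}(t)}{n!\,t^{2n-2}}=\frac{B_n(t,1)}{(n-1)!\,t^{n-1}}.
\]
The Toda equation becomes $\sum u_nz^n=z\exp(\sum u_nz^n/w_n)$, that is,
\begin{equation}\label{rec}
u_1=1,\qquad(n-1)u_n=\sum_{j=1}^{n-1}\frac j{w_j}u_ju_{n-j}.
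\end{equation}
If every $w_j$ is replaced by $1$, the solution is $T_n=n^{n-1}/n!$. Its generating function satisfies $T(we^{-w})=w$, and $we^{-w}=e^{-1-\psi}$. By induction, $T_n\le u_n\le T_nw_n^{1-n}$.

Fix $\kappa_0>0$, and let $n_0=\lceil\kappa_0/\delta\rceil$ and $N=\lfloor8\delta^{-1}\log(1/\delta)\rfloor$. By Stirling's formula, it suffices to show that, uniformly for $2n_0\le n\le N$,
\[
r_n:=u_n/y_n\to1,\qquad y_n=\frac\delta\pi\sqrt{w_n(1-w_n)}\;e^{n+ns(\kappa_n)}.
\]

\smallskip\noindent\emph{Step 1: rough bounds.}
We claim that for each small $\eta>0$ and all sufficiently small $\delta$,
\begin{align}
u_n&\le T_n\exp\sum_{l\le n}(\psi_l+\eta)&&(n\le N),\label{up}\\
u_n&\ge c_\eta u_m\exp\sum_{m<l\le n}(1+\psi_l-\eta)&&(n_0/2\le m\le n\le N).\label{low}
\end{align}

For \eqref{low}, choose $L$ and $\eta'>0$ such that $\sum_{i\le L}T_ie^{-(1+\psi-\eta)i}\ge(1+\eta')w$ for all $\kappa\ge\kappa_0/2$. The terms $j=n-i$, $i\le L$, of \eqref{rec} give $u_n\ge(1-o(1))w_n^{-1}\sum_{i\le L}T_iu_{n-i}$. This yields the induction step for $n>m+L$. The first $L$ steps follow from $u_n\ge u_{n-1}/w_{n-1}$ and $e^{1+\psi}\le e/w$.

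For \eqref{up}, we prove by induction the stronger bound in which $\psi_l+\eta$ is replaced by $\chi_l=\psi_l+\min(2\kappa_l^2,\eta)$. The numbers $\pi_j=jT_jT_{n-j}/((n-1)T_n)$ sum to $1$. We need
\[
\sum_j\pi_jw_j^{-1}e^{-\Delta_j}\le1,\qquad\text{where }\Delta_j=\sum_{l\le i}(\chi_{n-i+l}-\chi_l),\quad i=\min(j,n-j).
\]
If $2\kappa_n^2\le\eta$, then $\Delta_j\ge2\delta^2i(n-i)(n+1)\ge\kappa_n^2\ge\log(1/w_j)$, and we are done.

Otherwise $n\to\infty$, and convexity gives $\Delta_j\ge i\psi(\kappa_n/2)\ge c_\eta i\kappa_n$. Since $1/w_j\le e^{2\kappa_n}$, the terms with $i>L$ have an arbitrarily small sum if $L$ is a large constant. The terms with $j\le L$ contribute $O(1/n)$. The terms with $n-j\le L$ contribute at most
\[
(1+o(1))\,T(e^{-1-\psi_n-\eta})/w_n\le(1+o(1))e^{-\eta}.
\]
This proves \eqref{up}.

Take $\eta<\psi(\kappa_0/2)/4$. For $n_0\le n\le N$ and $i\le n/2$, the two bounds give
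\[
u_iu_{n-i}/u_n\le C\exp\big(2\eta i-i\psi(\kappa_n/2)\big)\le Ce^{-ci}.
\]

\smallskip\noindent\emph{Step 2: a linear recurrence.}
Now let $L=\lceil\log^2(1/\delta)\rceil$. Since $1/w_j\le\delta^{-16}$, Step 1 and \eqref{rec} give, for $n_0\le n\le N$,
\[
(1+O(\delta^2))r_n=\sum_{i\le L}q_{n,i}r_{n-i},\qquad q_{n,i}=\frac{u_iy_{n-i}}{(n-1)y_n}\Big(\frac{n-i}{w_{n-i}}+\frac i{w_i}\Big).
\]
Here $u_i=T_i(1+O(i^3\delta^2))$. Evaluating $w$, $\psi$ and their derivatives at $\kappa_n$, Taylor's formula gives
\[
q_{n,i}=\frac{T_i(we^{-w})^i}w\Big(1+\delta\Big(\frac{i^2\psi'}2+\frac{iw'}{2w(1-w)}\Big)+\frac{1-i(1-w)}n+O(\delta^2i^4)\Big).
\]
The weights $T_i(we^{-w})^i/w$ form the Borel distribution. It has exponential tails, mean $(1-w)^{-1}$ and second moment $(1-w)^{-3}$. Since $\psi'=-(1-w)w'/w$, both first-order terms average to zero. Thus $\sum_iq_{n,i}=1+O(\delta^2)$.

\smallskip\noindent\emph{Step 3: $r_n$ is nearly constant.}
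The recurrence gives $cr_{n-1}\le r_n\le2\max_{i\le L}r_{n-i}$. So the values of $r$ on the window $(n_0+L,n_0+2L]$ are within a factor $e^{O(L)}$ of each other. Let $\tilde r$ agree with $r$ on this window and satisfy the recurrence exactly beyond it, with the $q_{n,i}$ normalized to sum to $1$. Then $r_n/\tilde r_n=1+O(N\delta^2)=1+o(1)$.

The sequence $\tilde r$ is harmonic for the Markov chain that jumps from $n$ to $n-i$ with these probabilities. As $T_{i+1}<eT_i$, we have $q_{n,i+1}\le(1-c)q_{n,i}$. Hence the chain lands exactly on any given lower level with probability at least $c$. The oscillation of $\tilde r$ therefore shrinks by a factor $1-c$ from each window of length $L$ to the next. It follows that $r_n/r_N\to1$ uniformly for $2n_0\le n\le N$.

\smallskip\noindent\emph{Step 4: $r_N\to1$.}
A partition of $m$ with first row $m-j$ has content sum at most $\binom m2-mj/2$. These partitions have total Plancherel probability at most $\binom mj^2j!/m!$. Since $\kappa_N\ge7\log N$, it follows that
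\[
M_m^{(1)}(t)\sim e^{t\binom m2}/m!\qquad(N/2\le m\le N).
\]
By the multigraph expansion of Section \ref{sec:gas} and the bound $M_j^{(1)}(t)\le e^{t\binom j2}$,
\[
0\le M_N^{(1)}-K_N^{(1)}\le\sum_{1\le j\le N/2}\binom NjM_j^{(1)}M_{N-j}^{(1)}\le CM_N^{(1)}\sum_{j\ge1}(N^2e^{-\kappa_N})^j=o(M_N^{(1)}).
\]
So $K_N^{(1)}(t)\sim e^{t\binom N2}/N!$. With $\kappa=\kappa_N$, both $u_N$ and $y_N$ are then asymptotic to
\[
\frac{2\delta\kappa}\pi e^{-\kappa}\Big(\frac{e^{\kappa+2}}{4\kappa^2}\Big)^N.\qedhere
\]
\end{proof}

\begin{lem}\label{brw}
Consider a branching random walk started at $x$, with Poisson$(w)$ offspring and displacement density $k$. The probability that it visits $(-\infty,0)$ is the function $p(x)$ of \eqref{defp}. The integral \eqref{defgamma} converges, and $\gamma$ is positive and continuous in $\kappa$. With $\mu=\coth\kappa-1/\kappa$, uniformly for $\kappa$ in compact sets,
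\[
c\le e^{2\kappa x}p(x)\le1\quad(x\ge0),\qquad\lim_{x\to\infty}e^{2\kappa x}p(x)=\frac\gamma{2\kappa\mu}.
\]
\end{lem}

\begin{proof}
Conditioning on the first generation gives \eqref{defp}. Since $w\int k(y)e^{2\kappa y}dy=1$, the contraction in \eqref{defp} preserves the bound $p\le e^{-2\kappa x}$. Its fixed point depends continuously on $\kappa$.

Put $f=e^{2\kappa x}p$ and $\tilde k(y)=wk(y)e^{2\kappa y}$. Then
\[
r:=f-\tilde k*f=e^{2\kappa x}(p-wk*p)=O(e^{-2\kappa|x|}).
\]
So $\gamma=2\kappa\int r$ is finite and continuous in $\kappa$. The density $\tilde k$ has mean $\mu>0$, and $f$ is bounded and vanishes at $-\infty$. Hence $f=\sum_{j\ge0}\tilde k^{*j}*r$. The renewal theorem on the line \cite[Chapter XI]{Fe} gives $f(x)\to\mu^{-1}\int r$. The convergence is uniform, because $\tilde k$ ranges over a compact family of continuous densities supported in $[-1,1]$.

For the lower bound, note that for $x\ge0$
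\[
f(x)\ge e^{-w(k*p)(x)}\,(\tilde k*f)(x),\qquad w(k*p)(x)\le e^{-2\kappa x}.
\]
Let $(\xi_j)$ be the random walk from $x$ whose increments have density $\tilde k(-\cdot)$, and let $\tau$ be its first entrance time into $[-1,0)$. Iteration and Jensen's inequality give
\[
f(x)\ge e^{-2\kappa}\exp\Big(-\E\sum_{j<\tau}e^{-2\kappa\xi_j}\Big)\ge c,
\]
since the walk spends a bounded expected time in each unit interval. In particular $\gamma>0$.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{ALR} D. Accadia, D. Lewa\'nski and G. Ruzza. On the large genus of Hurwitz numbers. arXiv:2604.12880.
\bibitem{BaL} S. Barazer and B. Louf. High genus one part monotone Hurwitz numbers. arXiv:2604.01190.
\bibitem{BN} H. Berestycki and L. Nirenberg. On the method of moving planes and the sliding method. \emph{Bol. Soc. Brasil. Mat.} 22 (1991).
\bibitem{BL} T. Budzinski and B. Louf. Local limits of uniform triangulations in high genus. \emph{Invent. Math.} 223 (2021).
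\bibitem{CM} E. Carlsson and A. Mellit. A combinatorial formula for the nabla operator. Preprint (2020).
\bibitem{Ca} I. Cavey. Effective divisors and Newton--Okounkov bodies of Hilbert schemes of points on toric surfaces. arXiv:2203.02843.
\bibitem{CD} G. Chapuy and M. Do\l\k{e}ga. Non-orientable branched coverings, $b$-Hurwitz numbers, and positivity for multiparametric Jack expansions. \emph{Adv. Math.} 409 (2022).
\bibitem{CLW} G. Chapuy, B. Louf and H. Walsh. Random partitions under the Plancherel--Hurwitz measure, high genus Hurwitz numbers and maps. arXiv:2206.11315.
\bibitem{CRT} L. H. Y. Chen, M. Rai\v{c} and L. V. Th\`anh. On the error bound in the normal approximation for Jack measures. arXiv:1902.03476.
\bibitem{DF} M. Do\l\k{e}ga and V. F\'eray. Gaussian fluctuations of Young diagrams and structure constants of Jack characters. \emph{Duke Math. J.} 165 (2016).
\bibitem{DYZ} B. Dubrovin, D. Yang and D. Zagier. Classical Hurwitz numbers and related combinatorics. \emph{Mosc. Math. J.} 17 (2017).
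\bibitem{EFLW} A. Elvey Price, W. Fang, B. Louf and M. Wallner. Bivariate asymptotics via random walks: application to large genus maps. arXiv:2506.06924.
\bibitem{Fe} W. Feller. \emph{An Introduction to Probability Theory and Its Applications}, Vol. II, 2nd ed. Wiley (1971).
\bibitem{Fu} J. Fulman. Stein's method, Jack measure, and the Metropolis algorithm. \emph{J. Combin. Theory Ser. A} 108 (2004).
\bibitem{H1} M. Haiman. $t,q$-Catalan numbers and the Hilbert scheme. \emph{Discrete Math.} 193 (1998).
\bibitem{H2} M. Haiman. Vanishing theorems and character formulas for the Hilbert scheme of points in the plane. \emph{Invent. Math.} 149 (2002).
\bibitem{Ke} S. Kerov. Gaussian limit for the Plancherel measure of the symmetric group. \emph{C. R. Acad. Sci. Paris} 316 (1993).
\bibitem{LT} B. Louf and L. Teyssier. Very high genus double Hurwitz numbers via mixing times. arXiv:2610.16818.
\bibitem{Ok} A. Okounkov. Toda equations for Hurwitz numbers. \emph{Math. Res. Lett.} 7 (2000).
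\bibitem{Pi} J. Pitman. \emph{Combinatorial Stochastic Processes}. Lecture Notes in Math. 1875, Springer (2006).
\bibitem{PW} B. Pittel and N. Wormald. Counting connected graphs inside-out. \emph{J. Combin. Theory Ser. B} 93 (2005).
\bibitem{To} M. Toda. \emph{Theory of Nonlinear Lattices}, 2nd ed. Springer (1989).
\end{thebibliography}

\end{document}
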